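\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
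\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\crys}{\mathrm{cr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Density of global crystalline lifts]{$G$-valued deformation spaces and the density of global crystalline lifts}
\author{Claude}
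\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the density theorem of Gouv\^ea and Mazur for an arbitrary reductive group~$G$. If an odd $G$-valued mod~$p$ Galois representation of a totally real field has large image and satisfies suitable local conditions at~$p$, then its crystalline lifts are Zariski dense in its universal deformation space. We use no automorphic forms on the dual group of~$G$ and assume no vanishing of Selmer groups, so the result covers the exceptional groups. The proof rests on a new form of the infinite fern, which changes the refinement by one simple reflection at a time and proceeds by induction on the heights of roots.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The universal deformation space of a mod~$p$ Galois representation~\cite{Maz89} is a $p$-adic analytic space, and only countably many of its points can come from geometry. Gouv\^ea and Mazur~\cite{GM} discovered that for odd two-dimensional representations of $\Gal_\Q$ these points can nevertheless be Zariski dense. For a general reductive group~$G$, Bellovin and Gee~\cite{BG} computed the dimensions of the local deformation rings of fixed type. They deduced that for odd representations the global rings of fixed regular type have dimension at least one. This predicts that geometric lifts exist in abundance, and one would like to know whether they fill out the deformation space. We show that they do. We state the results first, and compare them with earlier work in Section~\ref{subsec: history}.

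Let $\cO$ be the ring of integers in a finite extension of~$\Qp$, with residue field~$\F$. Let $G$ be a possibly disconnected reductive group over~$\cO$, let $G'$ be the derived group of~$G^\circ$, and put $\fg=\Lie G'$. Let $F$ be a totally real field and $S$ a finite set of places containing those above~$p\infty$. Fix $\rhobar:\Gal_{F,S}\to G(\F)$ and a lift $\psi:\Gal_{F,S}\to(G/G')(\cO)$ of $\rhobar\bmod G'$. All lifts of $\rhobar$ are required to induce~$\psi$. We call $\rhobar$ \emph{odd} if the fixed space in $\fg_\F$ of each complex conjugation has dimension equal to the number of positive roots.

\begin{ithm}[Thm.\ \ref{thm: main}, Rem.\ \ref{rem: large}]\label{ithm: main}
Suppose that $\rhobar$ is odd, that $p\ge2(\dim\fg+1)$, and that $\fg_\F$ is an absolutely irreducible representation of $\Gal_{F(\zeta_p)}$. Suppose that for each $v|p$:
\begin{enumerate}
\item $\rhobar|_{\Gal_{F_v}}$ takes values in $G^\circ$, and has a crystalline lift of regular Hodge type;
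\item $H^2(\Gal_{F_v},\fg_\F)=0$.
\end{enumerate}
Let $R$ be the universal deformation ring of~$\rhobar$. Then the lifts which are crystalline of regular Hodge type at all $v|p$ are Zariski dense in the rigid analytic generic fibre of $\Spf R$, and in $\Spec R$.
\end{ithm}

The set $S$ is not enlarged, nothing is assumed at its places away from~$p$, and the global deformation problem may be obstructed. The adjoint representation can be replaced by others (Definition~\ref{defn: large}). For $G=\GSp_{n}$, for instance, it suffices that $p\ge2(n+1)$ and that $\rhobar|_{\Gal_{F(\zeta_p)}}$ is absolutely irreducible. The existence of local lifts in~(1) is clearly necessary. Without~(2) we prove density in a non-empty union of irreducible components. We do not prove that the lifts are automorphic, nor that $R$ is reduced.

Theorem~\ref{ithm: main} comes from a statement about families of local representations. A point of such a family is called \emph{good} if it is potentially crystalline of regular Hodge type, and its Weil--Deligne representation is a generic tame homomorphism to a maximal torus (Definition~\ref{defn: good}).

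\begin{ithm}[Thm.\ \ref{thm: fern}]\label{ithm: fern}
Let $Z$ be a reduced rigid space carrying families of $G^\circ$-valued representations of the groups $\Gal_{F_v}$, $v|p$, which are constant and crystalline modulo~$G'$. Let $B'$ be a Borel subgroup of~$G'$. Suppose that $Z$ has pure dimension $[F:\Q]\dim B'$, and that each good point is isolated among the de Rham points of its Hodge type. Then the crystalline good points are Zariski dense in every irreducible component of $Z$ which contains a good point.
\end{ithm}

\subsection{A short history of the problem}\label{subsec: history}
The theorem of~\cite{GM} concerns unobstructed modular representations, and B\"ockle~\cite{Boc} extended it to many obstructed ones. Chenevier~\cite{Che} recast the argument in terms of tangent spaces of trianguline deformations, and treated Hilbert modular forms and unitary groups in three variables. Hellmann, Margerin and Schraen~\cite{HMS} treated unitary groups of any rank. Under Taylor--Wiles hypotheses, they showed that the closure of the automorphic points is a union of irreducible components. Hernandez and Schraen~\cite{HS} gave another approach, with weaker hypotheses on the residual representation. Allen~\cite{All} showed, under a local hypothesis like~(2), that every component contains an automorphic point. We follow B\"ockle and Allen in the way that we use~(2). A different method, based on completed cohomology, is due to Emerton and Pa\v{s}k\=unas~\cite{EP}.

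These arguments all use Galois representations attached to automorphic forms on the group in question. In higher rank the infinite fern also uses the vanishing of adjoint Selmer groups at classical points. For a general $G$ neither input is available. For a group such as $E_8$ they cannot be borrowed from $\GL_n$ either, since every representation of $E_8$ with finite kernel has repeated weights. The geometric lifts known for general $G$ come from Ramakrishna's method, as developed by Fakhruddin, Khare and Patrikis~\cite{FKP}, and they are ramified at auxiliary primes. On the local side, Conti, Moakher and Quast~\cite{CMQ}, building on work of de Daruvar, have studied the trianguline variety for general~$G$ and the accumulation of crystalline points on it. For the existence of the local lifts in~(1), see~\cite{EG} and~\cite{Lin}.

To verify the hypotheses of Theorem~\ref{ithm: fern} we need global deformation rings of fixed type to be finite over~$\cO$. We prove this by comparing special fibres of local deformation rings, an idea which we take from Allen--Calegari~\cite{AC} and Emerton--Gee--Pan--Zhu~\cite{EGPZ}. The latter paper treats $\GL_2$. It observes that higher dimensions would follow if all crystalline representations with consecutive Hodge--Tate weights were potentially diagonalizable. Proposition~\ref{prop: special fibre} is a weaker statement which is enough for us.

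\subsection{Some details of the proof}
Let $Y$ be a component of the closure of the good points, and let $x$ be a good smooth point of~$Y$. As in~\cite{Che}, we want the map
\[T_xY\to\bigoplus_{v|p}H^1(\Gal_{F_v},\fg)/H^1_f(\Gal_{F_v},\fg)\]
to be surjective. Each non-critical refinement of $x$ defines a trianguline family through~$x$, a leaf of the fern, which lies in~$Y$. The classical argument needs the leaves to be \'etale over weight space, and it needs many refinements of the same point at once. We avoid both requirements.

First, we choose $x$ so that the kernel of the map above is as small as possible. A leaf is generically \'etale over weight space when given its reduced structure. If its tangent space at $x$ did not surject onto that of weight space, we could shrink the kernel by moving along it. This replaces the vanishing of the Selmer group.

Second, we use only two refinements at a time, which differ by a simple reflection~$s$. Relative to a refinement, the directions still to be found in $T_xY$ are indexed by the positive roots. Given such a root, we choose $s$ lowering its height. We then move in the corresponding paraboline family to another minimal point, at which both refinements are non-critical. There the required directions are present by induction on the height, and semicontinuity carries them back to~$x$. The only critical refinements that must be analysed occur in semisimple rank one. The equation that appears there is that of the local model of Breuil, Hellmann and Schraen~\cite{BHS}. Throughout, we vary the weights at a single embedding, as in Ding's partially de Rham families~\cite{Din}.

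Section~\ref{sec: families} contains preliminaries on $(\varphi,\Gamma)$-modules, and Theorem~\ref{ithm: fern} is proved in Section~\ref{sec: fern}. Section~\ref{sec: local} contains two results on local deformation rings. They are combined with Theorem~\ref{ithm: fern} in Section~\ref{sec: global}.

\subsection{Notation and conventions}\label{subsec: notation}
We write $E=\cO[1/p]$ and let $\varpi$ be a uniformizer. We replace $E$ by finite extensions without comment. Points of rigid spaces are $\Qpbar$-points, and ``near $x$'' means on a small enough affinoid neighbourhood of~$x$. The cyclotomic character $\varepsilon$ has weight~$1$. Characters of $W_K$ and of $K^\times$ are identified, with geometric Frobenius elements corresponding to uniformizers.

Suppose that a morphism $Y\to\mathbf{A}^\ell$ of rigid spaces is quasi-finite at~$y$. Then $y$ has arbitrarily small affinoid neighbourhoods which are finite over polydiscs. If all components of $Y$ through $y$ have dimension at least~$\ell$, then every irreducible component of a small such neighbourhood surjects onto the polydisc.

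The letter $H$ denotes a split connected reductive group, with derived group $H'$ and split maximal torus~$T$. We put $T'=T\cap H'$ and $\fg=\Lie H'$. For subgroups $T,B,P$ of $H$ we write $\ft,\fb,\fp$ for the Lie algebras of their intersections with~$H'$, and $\fn$ is the nilradical of~$\fb$. We let $\ell=\dim\ft$, and $N$ is the number of positive roots.

\section{Families of $(\varphi,\Gamma)$-modules}\label{sec: families}

\subsection{Change of weights}\label{subsec: weights}
Let $K/\Qp$ be finite, with set of embeddings~$\Sigma_K$. For an affinoid $E$-algebra $A$ we consider $(\varphi,\Gamma)$-modules over the Robba ring $\cR_A$ of~$K$. We use the following facts from \cite[4.4.3, 4.4.5, 6.2.8, 6.2.14]{KPX}.
\begin{itemize}
\item If $A$ is Artinian, each module of rank one is $\cR_A(\delta)$ for a unique character $\delta:K^\times\to A^\times$.
\item The cohomology of $M$ is computed, compatibly with base change, by a complex of finite projective $A$-modules in degrees $0,1,2$. Its Euler characteristic is $-[K:\Qp]\rank M$. So if $H^0(M_x)=H^2(M_x)=0$, then near $x$ the sheaf $H^1(M)$ is locally free and commutes with base change.
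\item $H^0(\cR_E(\delta))\ne0$ only if $\delta=\prod\sigma^{k_\sigma}$ with all $k_\sigma\le0$, and $H^2(\cR_E(\delta))\ne0$ only if $\delta=|\cdot|\prod\sigma^{k_\sigma}$ with all $k_\sigma\ge1$.
\end{itemize}
We call $\delta$ \emph{generic} if it is the product of an algebraic character and a smooth character other than $1$ and $|\cdot|$.

For $\sigma\in\Sigma_K$ let $t_\sigma$ be the usual factor of~$t$, so that $t_\sigma\cR\cong\cR(\sigma)$. The quotient $M/t_\sigma M$ is determined by the Sen module, which is projective over $K(\mu_{p^m})\otimes_{K,\sigma}A$ for large~$m$. Enlarging $E$ and projecting to one factor, we get a finite projective $A$-module $S_\sigma(M)$ with its Sen operator~$\Theta_\sigma$. On $\cR_A(\delta)$ this operator is the weight $\wt_\sigma(\delta)$.

A factorisation of the characteristic polynomial of $\Theta_\sigma$ into coprime monic factors gives a decomposition $S_\sigma(M)=S_1\oplus S_2$. The preimage $M'\subset M$ of $S_2$ is a $(\varphi,\Gamma)$-module containing $t_\sigma M$, in which the weights of $S_1$ have been raised by~$1$. In $t_\sigma^{-1}M'\supset M$, the weights of $S_2$ have been lowered by~$1$.

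Suppose that $\Theta_\sigma$ is killed by a monic polynomial with integer roots. Iterating these operations gives a lattice $M^{\flat\sigma}\subset M[1/t_\sigma]$ on which $\Theta_\sigma$ is nilpotent. For $k>0$, any morphism $M_1^{\flat\sigma}\to t_\sigma^{-k}M_2^{\flat\sigma}$ vanishes on Sen modules. Hence this lattice is unique, and $M\mapsto M^{\flat\sigma}$ is an exact tensor functor compatible with base change. Put $D_\sigma(M)=S_\sigma(M^{\flat\sigma})$, and let $\nu_\sigma$ be its Sen operator.

Now let $A$ be Artinian, and let $\Fil^iD_\sigma(M)$ be the image of $t_\sigma^iM\cap M^{\flat\sigma}$. Then $D_\sigma$ is the $\sigma$-part of Fontaine's functor $D_{\mathrm{pdR}}$; see \cite{Fon} and \cite[\S\S3.1--3.2]{BHS}. It is a strictly exact tensor functor to filtered modules, $\nu_\sigma$ preserves the filtration, and $\mathrm{gr}^{-k}$ is the generalised $k$-eigenspace in $S_\sigma(M)$. The module $M$ is de Rham if and only if all the $\nu_\sigma$ vanish. If $M$ is potentially crystalline over $E$ with Weil--Deligne representation $\bigoplus\chi_i$, then its modification at all $\sigma$ is $\bigoplus\cR(\chi_i)$, and $M$ is recovered from this and the filtrations~\cite{Ber}.

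If $\Theta_\sigma=0$ on~$M$, we define $\theta_\sigma:H^1(M)\to S_\sigma(M)$ as follows: given an extension of $\cR$ by~$M$, apply $\Theta_\sigma$ to a lift of~$1$.

\begin{lem}\label{lem: cohomology}
Let $M$ be a successive extension of modules $\cR_E(\delta)$ with $\delta$ generic. Let $J\subset\Sigma_K$ be such that $\Theta_\sigma=0$ on $M$ for $\sigma\in J$. Then $(\theta_\sigma):H^1(M)\to\bigoplus_{\sigma\in J}S_\sigma(M)$ is surjective, and its kernel has dimension $(|\Sigma_K|-|J|)\rank M$.
\end{lem}
\begin{proof}
By Hilbert's Theorem~90, the Sen module at $\sigma\in J$ has a $\Gamma$-invariant basis. So differentiation of cocycles identifies $H^1(M/t_\sigma M)$ with $S_\sigma(M)$. The cokernel of our map therefore embeds in $H^2(\prod_{\sigma\in J}t_\sigma\cdot M)$, which is zero. Finally $\dim H^1(M)=|\Sigma_K|\rank M$.
\end{proof}

\subsection{Parabolic structures}
An \emph{$H$-module} $\Delta$ over an affinoid $Z$ is an exact tensor functor from representations of $H$ to $(\varphi,\Gamma)$-modules over~$Z$. We always assume that its restriction to representations of $H/H'$ is constant. There are then Kodaira--Spencer maps $T_yZ\to H^1(\Delta_y(\fg))$.

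For a parabolic subgroup~$P$, a \emph{$P$-structure} on $\Delta$ is a $(\varphi,\Gamma)$-equivariant section of the associated $H/P$-bundle. It extends $\Delta$ to representations of~$P$. For a Borel subgroup $B\supset T$, a $B$-structure has locally a \emph{parameter} $\delta:K^\times\to T(\cO(Z))$. As in~\cite{CMQ}, we handle these structures through Pl\"ucker coordinates.

\begin{lem}\label{lem: loci}
Let $x\in Z$, and fix a $P$-structure on $\Delta_x$ with $H^0(\Delta_x(\fg/\fp))=0$.
\begin{enumerate}
\item Near $x$ there is a closed subspace $Z_P\ni x$ over which the $P$-structure extends, with the following property. An Artinian thickening in $Z$ of a point $y\in Z_P$ lies in $Z_P$ if and only if the $P$-structure at $y$ extends to it. We have
\[T_yZ_P=\ker\bigl(T_yZ\to H^1(\Delta_y(\fg/\fp))\bigr).\]
\item Let $I$ be the ideal of $Z_P$ in $(\hO_{Z,x},\m)$. There is a class $o\in H^1(\Delta_x(\fg/\fp))\otimes I/\m I$ whose coefficients span $I/\m I$. If $\Theta_\sigma=0$ on $\Delta_x$, then $\pm\theta_\sigma(o)$ is the class of $\Theta_\sigma\in S_\sigma(\Delta(\fg))$ modulo any lift to $\hO_{Z,x}/\m I$ of the parabolic subalgebra $S_\sigma(\Delta(\fp))$.
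\item Let $\fq\subset\fg$ be a $P$-stable subspace with $H^0(\Delta_x(\fg/\fq))=H^2(\Delta_x(\fg/\fq))=0$. For $y\in Z_P$ near~$x$, the dimension of $\ker(T_yZ\to H^1(\Delta_y(\fg/\fq)))$ is at most its value at~$x$.
\end{enumerate}
\end{lem}
\begin{proof}
Embed $H/P$ in $\mathbf{P}(V)$ for a representation~$V$. A $P$-structure is a $(\varphi,\Gamma)$-stable rank one direct summand of the module $\Delta(V)$ which satisfies the equations of $H/P$. Let $\mathcal{T}$ be the space of characters of~$K^\times$. Locally on $Z\times\mathcal{T}$, the cohomology of $\Delta(V)(\delta^{-1})$ is computed by a complex of vector bundles $C^0\to C^1\to C^2$. So non-zero maps $\cR(\delta)\to\Delta(V)$, up to scalars, are parametrised by a closed subspace of $\mathbf{P}(C^0)$.

Near the given point, the universal map is the inclusion of a direct summand. Indeed its zero locus is $\varphi$-stable, so this can be checked over a closed fundamental annulus, which is quasi-compact. The equations of $H/P$ say that finitely many elements of groups $H^0(\Delta(V')(\delta^{-j}))$ vanish, which is a closed condition. We obtain a space $Z_P\to Z$ whose completed local rings classify deformations of $P$-structures. Its relative tangent space at the given point is $H^0(\Delta_x(\fg/\fp))=0$, so it is an immersion near that point.

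Consider a surjection of Artinian rings whose kernel $I'$ is killed by the maximal ideal. A $P$-structure lifts as a section of the $H/P$-bundle. The differences between this lift and its translates by $\varphi$ and $\Gamma$ form a cocycle in $\Delta_y(\fg/\fp)\otimes I'$, whose class is the obstruction to an equivariant lift. This gives the tangent space in~(1). Applied to $\hO_{Z,x}/(\m I+\m^j)\to\hO_{Z,x}/(I+\m^j)$ for large~$j$, it gives~$o$. By~(1), $o$ remains non-zero in every non-zero quotient of $I/\m I$. Reducing the cocycle modulo $t_\sigma$ and differentiating along $\Gamma$ gives the formula for $\theta_\sigma(o)$.

For (3), the sheaf $\mathcal{H}=H^1(\Delta(\fg/\fq))$ on $Z_P$ is locally free near $x$ and commutes with base change. Let $\Omega=\Omega^1_Z|_{Z_P}$, and pull $\Delta$ back along $\cO_Z\to\cO_{Z_P}\oplus\Omega$, $f\mapsto(f,df)$. This gives a section of $\mathcal{H}\otimes\Omega$ inducing the Kodaira--Spencer maps. The kernel in (3) is dual to the fibre at $y$ of the coherent sheaf $\operatorname{coker}(\mathcal{H}^\vee\to\Omega)$.
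\end{proof}

\section{The infinite fern}\label{sec: fern}

\subsection{Good points}
Fix finitely many finite extensions $K_v/\Qp$, and put
\[\Sigma=\coprod_v\Sigma_{K_v},\qquad D=|\Sigma|(\ell+N).\]
Let $Z$ be a rigid space with continuous homomorphisms $\rho_v:\Gal_{K_v}\to H(\cO(Z))$. We assume that each $\rho_v\bmod H'$ is constant and crystalline.

\begin{defn}\label{defn: good}
A point $x\in Z$ is \emph{good} if each $\rho_{v,x}$ is potentially crystalline of regular Hodge type, and its Weil--Deligne representation is conjugate to a tamely ramified homomorphism $\chi_v:W_{K_v}\to T(\Qpbar)$ with $\alpha\circ\chi_v\ne1,|\cdot|^{\pm1}$ for all roots~$\alpha$.
\end{defn}

Let $x$ be good and let $\sigma\in\Sigma$. Then $\ff_\sigma=\Fil^0D_\sigma(\fg)$ is a Borel subalgebra of $D_\sigma(\fg)\cong\fg$. Over each Artinian quotient of $\hO_{Z,x}$, the functor $V\mapsto D_\sigma(V)$ is a fibre functor with an exact $\otimes$-filtration. By \cite[\S2.7]{BG} these functors can be trivialised compatibly so that the filtration is constant. Thus $\nu_\sigma$ becomes an element of $\ff_\sigma\otimes\m$, that is, a tuple of $\ell+N$ elements of $\hO_{Z,x}$. We write
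\[d\nu=(d\nu_\sigma):T_xZ\to\bigoplus_{\sigma\in\Sigma}\ff_\sigma.\]
The target has dimension~$D$. The ideal generated by all the $\nu_\sigma$ cuts out the de Rham deformations of~$x$. These have the same Hodge and inertial types as~$x$. They are potentially crystalline, because no $\alpha\circ\chi_v$ equals $|\cdot|^{\pm1}$.

We say that $Z$ is \emph{quasi-transverse} at $x$ if all irreducible components of $Z$ through $x$ have dimension at least~$D$, and $\hO_{Z,x}/(\nu_\sigma:\sigma\in\Sigma)$ is Artinian. These components then have dimension exactly~$D$.

\begin{thm}\label{thm: fern}
Suppose that $Z$ is reduced, and quasi-transverse at every good point. Then the Zariski closure of the good points is the union of the irreducible components of $Z$ which contain a good point. The crystalline good points at which $Z$ is smooth and $d\nu$ is bijective are Zariski dense in this union.
\end{thm}

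\subsection{The leaves}\label{subsec: leaves}
Fix a good point $x$ and $\tau\in\Sigma$. Let $v$ be the index to which $\tau$ belongs, and write $K=K_v$ and $\chi=\chi_v$.

Choose a faithful representation of~$H$. For each $\sigma\ne\tau$, impose first that its Sen polynomial at $\sigma$ is equal to that at~$x$, and then that $\nu_\sigma=0$. This defines a closed subspace $Z_\tau$ of a neighbourhood of~$x$, and at every good point $y\in Z_\tau$ we have
\[\hO_{Z_\tau,y}=\hO_{Z,y}/(\nu_\sigma:\sigma\ne\tau).\]
The Hodge types at the $\sigma\ne\tau$ are constant on $Z_\tau$ near~$x$. For $v'\ne v$, the family $\rho_{v'}$ is de Rham on $Z_\tau^\red$, so it has a family of Weil--Deligne representations with locally constant inertial type \cite[Thm.~C]{BC}. At~$x$, Frobenius is a regular semisimple element of the identity component of the centraliser of inertia. This condition and the inequalities in Definition~\ref{defn: good} are open. So after shrinking, the conditions of that definition for $v'\ne v$ hold at all points of~$Z_\tau$.

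Let $\Delta$ be the $H$-module over $Z_\tau$ obtained from $\rho_v$ by applying $\flat\sigma$ for all $\sigma\in\Sigma_K\setminus\{\tau\}$. Thus $\Theta_\sigma=0$ on $\Delta$ for these~$\sigma$. The $H$-module $\Delta_x^{\flat\tau}$ is induced from the $T$-module $\cR(\chi)$. This identifies $D_\tau(\fg)$ with~$\fg$, up to conjugation by~$T$.

We call a Borel subgroup $B\supset T$ \emph{non-critical} (at $x$ and~$\tau$) if
\[\fg=\fn\oplus\ff_\tau.\]
Such a $B$ exists, because the Weyl translates of the big cell cover the flag variety. The Hodge filtration at $\tau$ is then split by a cocharacter of~$B$. So $\Delta_x$ has a $B$-structure with parameter $\chi\cdot(\lambda\circ\tau)$, where $\lambda\in X_*(T)$ is strictly dominant. We call this a non-critical $B$-structure. The composite of its parameter with any root is generic. For each parabolic $P\supset B$, Lemma~\ref{lem: loci} therefore gives a subspace $Z_P\subset Z_\tau$ near~$x$.

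\begin{lem}\label{lem: accumulation}
Let $Y\subset Z_\tau$ be locally closed and let $y_0\in Y$. Let $\delta:K^\times\to T(\cO(Y))$ be a character which agrees with $\Delta$ modulo~$H'$, with $\wt_\sigma(\delta)=0$ for $\sigma\ne\tau$. Assume that:
\begin{itemize}
\item $\delta_{y_0}=\chi_0\cdot(\lambda_0\circ\tau)$, with $\chi_0$ tame and $\lambda_0\in X_*(T)$;
\item $\kappa=\wt_\tau(\delta):Y\to\lambda_0+\ft$ is quasi-finite at $y_0$;
\item the components of $Y$ through $y_0$ have dimension at least~$\ell$.
\end{itemize}
Then $y_0$ has arbitrarily small affinoid neighbourhoods $U\subset Y$ with the following properties.
\begin{enumerate}
\item Let $\xi:\cO_K^\times\to T'(E)$ be tame and let $c_0>0$. The points $y$ with $\delta_y=\chi_y\cdot(\lambda_y\circ\tau)$, where $\chi_y|_{\cO_K^\times}=\xi$ and $\lambda_y\in X_*(T)$ satisfies $\langle\alpha,\lambda_y\rangle>c_0$ for all $\alpha>0$, are Zariski dense in~$U$.
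\item If $c_0$ is large, $y$ is such a point, and $\Delta_y$ has a $B$-structure with parameter $\delta_y$, then $y$ is good and this $B$-structure is non-critical.
\end{enumerate}
\end{lem}
We refer to these points, for large $c_0$, as the \emph{dominant points} of $(Y,\delta)$.
\begin{proof}
Choose $U$ finite over a polydisc about $\lambda_0$, with every component surjecting. If $U$ is small, then $\delta(z)=\delta_{y_0}(z)\exp((\kappa-\lambda_0)\log\tau(z))$ for $z\in\cO_K^\times$. Let $\omega:\cO_K^\times\to E^\times$ be the Teichm\"uller lift of the reduction of~$\tau$, and fix a large~$a$. Suppose that $\kappa(y)=\lambda_y=\lambda_0+p^a\mu$ with $\mu\in X_*(T')$. Then $\chi_y=\chi_0\cdot(\mu\circ\omega)^{-p^a}$ on $\cO_K^\times$. Since $\rho_v\bmod H'$ is crystalline, $\chi_0(\cO_K^\times)\subset T'$. So the condition $\chi_y|_{\cO_K^\times}=\xi$ defines a congruence class of~$\mu$. The sufficiently dominant members of this class give a Zariski dense subset of the polydisc, which proves~(1).

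In (2), the weights of $\Delta_y(\fn)$ at $\tau$ are positive, so $D_\tau(\fn)\cap\Fil^0D_\tau(\fg)=0$. The element $\nu_\tau$ lies in this intersection, and hence vanishes. Thus $\rho_{v,y}$ is de Rham of regular Hodge type. Its Weil--Deligne representation takes values in~$B$, with image $\chi_y$ in~$T$. For a uniformizer $\pi$ of~$K$, the valuation of $\alpha(\delta_y(\pi))$ is bounded on~$U$. So for large $c_0$ we have $\alpha\circ\chi_y\ne1,|\cdot|^{\pm1}$ for all roots~$\alpha$. It follows that the representation of $W_K$ is conjugate in $B$ to~$\chi_y$, and that the monodromy operator is zero. The vanishing of the intersection above says that $B$ is non-critical.
\end{proof}

\begin{lem}\label{lem: leaves}
Let $B$ be non-critical at~$x$.
\begin{enumerate}
\item If $\fq\supset\fb$ is a $B$-stable subspace of $\fg$, then the kernel of $T_xZ_\tau\to H^1(\Delta_x(\fg/\fq))$ is the preimage of $\fq\cap\ff_\tau$ under $d\nu_\tau$.
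\item Let $\delta$ be the parameter over $Z_B$, and let $\kappa=\wt_\tau(\delta)$. Then $\kappa-\lambda$ and $\nu_\tau$ generate the same ideal of $\hO_{Z_B,x}$. On $T_xZ_B$, the map $d\kappa$ is the composite of $d\nu_\tau$ with the isomorphism $\fb\cap\ff_\tau\to\ft$.
\item Suppose that $Z$ is quasi-transverse at~$x$. For $P\supset B$, the components of $Z_P$ through $x$ have dimension at least $\dim\fp-N$. Moreover Lemma~\ref{lem: accumulation} applies to $(Z_B,\delta)$ at~$x$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The module $M=\Delta_x(\fg/\fq)$ has negative weights at~$\tau$. So $M^{\flat\tau}\subset M$, and the quotient is a torsion module whose Sen weights are non-zero. Hence $H^1(M^{\flat\tau})=H^1(M)$. By Lemma~\ref{lem: cohomology} with $J=\Sigma_K$, this space is identified with $\bigoplus_\sigma D_\sigma(M)$. The class of a tangent vector has components $\pm d\nu_\sigma\bmod\fq$, and those with $\sigma\ne\tau$ vanish on $T_xZ_\tau$.

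(2) Over an Artinian quotient of $\hO_{Z_B,x}$, the element $\nu_\tau$ lies in $D_\tau(\fb)\cap\Fil^0$. This intersection projects isomorphically to~$\ft$, and the image of $\nu_\tau$ is $\kappa-\lambda$.

(3) The subspace $Z_\tau$ is cut out formally by $D-(\ell+N)$ equations. The class $o$ of Lemma~\ref{lem: loci}(2) is killed by $\theta_\sigma$ for all $\sigma\ne\tau$. By Lemma~\ref{lem: cohomology}, $Z_P$ is therefore cut out formally in $Z_\tau$ by $\dim\fg/\fp$ equations. This gives the bound, which is $\ell$ for $P=B$. By~(2), $\kappa$ is quasi-finite at~$x$.
\end{proof}

\subsection{Changing the refinement by a simple reflection}
Keep $x$, $\tau$ and a non-critical~$B$. Let $\alpha$ be a simple root, $s$ its reflection, and $P\supset B$ the corresponding parabolic of semisimple rank one. The Borel subgroups of $P$ containing $T$ are $B$ and $sBs^{-1}$. We call $y\in Z_P$ \emph{doubly non-critical} if it is good and its $P$-structure is induced by two different non-critical $B$-structures.

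The image of $B$ under $P\to\PGL_2$ lifts to the subgroup $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ of $\GL_2$. So a $B$-structure with parameter $\delta$ gives an extension of $\cR$ by $\cR(\alpha\circ\delta)$, with class $e_\alpha\in H^1(\cR(\alpha\circ\delta))$. At~$x$, the space $D_\tau$ of this extension is the sum of two $T$-stable lines. The Hodge line $\Fil^0$ is different from the first, and it equals the second if and only if $e_\alpha=0$. The space $\fp\cap\ff_\tau$ maps isomorphically to the stabiliser of the Hodge line in the Levi quotient of~$\fp$. We conclude:
\begin{itemize}
\item $x$ is doubly non-critical if and only if $e_\alpha\ne0$ at~$x$;
\item in that case, the two Borel subalgebras meet $\ff_\tau$ in different hyperplanes of $\fp\cap\ff_\tau$.
\end{itemize}
The same holds at any good point with a non-critical $B$-structure. Note that near $x$ the class $e_\alpha$ is a section of a vector bundle on~$Z_B$.

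\begin{prop}\label{prop: rank one}
Suppose that $Z$ is quasi-transverse at every good point. Then $Z_P$ has doubly non-critical points arbitrarily close to~$x$.
\end{prop}
\begin{proof}
If $e_\alpha$ does not vanish on $Z_B^\red$ near~$x$, we can take dominant points of~$Z_B$. So we assume that it does vanish. We may replace $x$ by any nearby dominant point of~$Z_B$.

\emph{Step 1: the companion locus.} The splitting gives a second $B$-structure over $Z_B^\red$, which has parameter $s(\delta)$ and induces the same $P$-structure. Let $C$ be the locus of Lemma~\ref{lem: loci} for this second structure. Near $x$ we have $Z_B^\red\subset C\subset Z_P$. Let $\kappa_C$ be the weight at $\tau$ of the parameter over~$C$.

Choose a dominant point $y_1$ of $(Z_B^\red,s(\delta))$ close to~$x$. It is good, and the second structure is non-critical there. By Lemma~\ref{lem: leaves}, $\kappa_C$ is quasi-finite at~$y_1$, and hence at all points of $C$ near~$y_1$. Now apply Lemma~\ref{lem: accumulation} to $(Z_B^\red,\delta)$ at~$y_1$, and replace $x$ by a dominant point close to~$y_1$. We may thus assume that $\kappa_C$ is quasi-finite at~$x$.

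\emph{Step 2: a module of rank two.} Let $\widetilde H\to H$ be a central extension by a torus, with simply connected derived group. The representation $\rho_{v,x}$ has a de Rham lift to $\widetilde H$ \cite[\S3.2]{Pat}. Near $x$ the cocycle $\rho_v\rho_{v,x}^{-1}$ takes values in a small neighbourhood of the identity of~$H'$, so it lifts by means of the exponential map. Thus $\rho_v$ lifts to $\widetilde H$ near~$x$. This changes neither the $\nu_\sigma$ nor the flag bundles.

The Levi quotient $\widetilde L$ of the preimage of $P$ has a two-dimensional representation lifting its map to $\PGL_2$. Let $M$ be the resulting $(\varphi,\Gamma)$-module over~$Z_P$. After twisting by a power of $t_\tau$, we have
\[M_x=\cR(\chi_1\tau^k)\oplus\cR(\chi_2),\qquad\chi_1/\chi_2=\alpha\circ\chi,\qquad k=\langle\alpha,\lambda\rangle>0,\]
with $\chi_1,\chi_2$ smooth. The $B$-structures inducing the given $P$-structure correspond to the saturated rank one submodules of~$M$. In particular $C$ is the locus where $\cR(\chi_2)\subset M_x$ deforms.

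Near $x$ the weights of $M$ at $\tau$ are $k+h_1$ and $h_2$, for functions $h_i$ vanishing at~$x$. Together with the weights of the characters of~$\widetilde L$, they define a map $\kappa:Z_P\to\lambda+\ft$ with $\alpha(\kappa)=k+h_1-h_2$. The $h_i$ vanish where $\kappa=\lambda$, and $\kappa_C=s(\kappa)$ on~$C$.

Lower the first weight $k$ times, to get modules
\[M=M_k\subset M_{k-1}\subset\dots\subset M_0\]
near~$x$, where $M_j$ has weights $j+h_1$ and~$h_2$. For $j\ge1$, the submodule $M_{j+1}$ is the preimage of the $h_2$-eigenline in $S_\tau(M_j)$. The submodule $M_1$ is the preimage of a line $\Fil\subset S_\tau(M_0)$ on which $\Theta_\tau$ acts by~$h_2$. Choose a basis $f_1,f_2$ of $S_\tau(M_0)$ with $f_2$ spanning~$\Fil$, and write
\[\Theta_\tau f_1=h_1f_1+wf_2,\qquad\Theta_\tau f_2=h_2f_2.\]
Let $A=\hO_{Z_P,x}$. Over Artinian quotients of $A$ we have $M_0=M^{\flat\tau}$, and in particular $w(x)=0$. The element $\nu_\tau$ lies in $D_\tau(\fp)\cap\Fil^0$, which injects into the Levi quotient. Therefore $(\nu_\tau)=(\kappa-\lambda,w)$ as ideals of~$A$.

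\emph{Step 3: the critical leaf.} We have $M_{0,x}=\cR(\chi_1)\oplus\cR(\chi_2)$. Let $C_0\subset Z_P$ be the locus where the second summand deforms to a saturated submodule $\cR(\eta)\subset M_0$. Over $C_0$, the line $S_\tau(\cR(\eta))$ is spanned by $f_2+uf_1$, where $u(x)=0$. Lift $u$ to~$A$, and put
\[g=h_1-h_2-uw.\]
Then
\[\Theta_\tau(f_2+uf_1)=(h_2+uw)(f_2+uf_1)+ug\,f_1.\]
By Lemma~\ref{lem: cohomology}, $(\theta_\sigma)_{\sigma\in\Sigma_K}$ is injective on $H^1(\cR(\chi_1/\chi_2))$. The class $o$ for $C_0$ has $\theta_\sigma(o)=0$ for $\sigma\ne\tau$, and $\theta_\tau(o)=\pm ug$. By Lemma~\ref{lem: loci}(2), the ideal of $C_0$ in $A$ is~$(ug)$.

On $C_0$ we have $\wt_\tau(\eta)=h_2+uw=h_1-g$. Let $W\subset C_0$ be the closed subspace defined by $\wt_\tau(\eta)=h_1$. Then $\hO_{W,x}=A/(g)$. By Lemma~\ref{lem: leaves}(3), the components of $W$ through $x$ have dimension at least~$\ell$.

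We claim that $\kappa|_W$ is quasi-finite at~$x$. A prime of $A$ containing $g$ and $\kappa-\lambda$ contains $u$ or~$w$. If it contains~$w$, then it contains all the~$\nu_\sigma$, so it is maximal by quasi-transversality. Now work over an Artinian quotient of $A/(g,u)$. There $S_\tau(\cR(\eta))=\Fil$, so $\cR(\eta)$ is a saturated submodule of~$M_1$. It has weight~$h_2$, so by induction on $j$ it is a saturated submodule of each~$M_j$, and finally of~$M$. Thus $A/(g,u)$ is a quotient of $\hO_{C,x}$. By Step~1, a prime containing $g$, $u$ and $\kappa-\lambda$ is maximal. This proves the claim.

\emph{Step 4: its dominant points.} The character $\eta\tau^k$ and the characters of $\widetilde L$ define $\delta':K^\times\to T(\cO(W))$, with $\wt_\tau(\delta')=\kappa$ and $\delta'_x=s(\chi)\cdot(\lambda\circ\tau)$. By Step~3, Lemma~\ref{lem: accumulation} applies to $(W,\delta')$. Let $y$ be a dominant point close to~$x$.

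The saturated submodule $\cR(\eta_y)\cap M_y$ of $M_y$ is $t_\tau^j\cR(\eta_y)$ for some $j\ge0$. Its weight $h_1(y)+j$ is either $k+h_1(y)$ or $h_2(y)$. Since $h_1(y)-h_2(y)$ is a positive integer, we have $j=k$. So $\Delta_y$ has a $B$-structure with parameter $\delta'_y$ inducing its $P$-structure. Hence $y$ is good, and this $B$-structure is non-critical.

Write $\det M=\cR(\eta\eta'\tau^k)$ over~$W$. If $e_\alpha$ vanished at~$y$, then $\Hom(\cR(\eta'_y),M_y)$ would be non-zero. But $\eta'_x=\chi_1$, and
\[\Hom(\cR(\chi_1),M_x)=H^0(\cR(\tau^k))\oplus H^0(\cR(\chi_2/\chi_1))=0.\]
By semicontinuity this group also vanishes near~$x$. So $y$ is doubly non-critical.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: fern}}
Each irreducible component of $Z$ satisfies the hypotheses. So we may assume that $Z$ is irreducible and has a good point; it then has dimension~$D$. Let $Z'$ be the reduced Zariski closure of the good points. Let $Y$ be any non-empty Zariski open subset of the smooth locus of~$Z'$. It is enough to find a crystalline good point $x\in Y$ at which $d\nu:T_xY\to\bigoplus\ff_\sigma$ is surjective. Indeed, this forces $Z'=Z$, and then $d\nu$ is bijective at~$x$.

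The set $Y$ contains good points. For such a point~$x$, put
\[c(x)=\dim\ker(d\nu|_{T_xY}).\]
Let $c$ be the least value of this function, and call $x$ \emph{minimal} if $c(x)=c$.

Fix~$\tau$. We write $Y_\tau$ and $Y_P$ for the scheme-theoretic intersections of $Y$ with $Z_\tau$ and~$Z_P$. They are the spaces of Section~\ref{subsec: leaves} for the family over~$Y$. Put
\[J_x=d\nu_\tau(T_xY_\tau)\subset\ff_\tau.\]
Call a subspace $\fq\subset\fg$ \emph{full} at $x$ if $\fq\cap\ff_\tau\subset J_x$. Subspaces of full subspaces are full. If $B$ is non-critical, then $\fg=\fn\oplus\ff_\tau$, and so
\begin{equation}\label{eqn: sum}
\text{the sum of two full subspaces containing $\fn$ is full.}
\end{equation}
For a $B$-stable $\fq\supset\fb$, let $d(x,\fq)$ be the dimension of the kernel of $T_xY_\tau\to H^1(\Delta_x(\fg/\fq))$. By Lemma~\ref{lem: leaves}(1),
\begin{equation}\label{eqn: count}
d(x,\fq)=c(x)+\dim(J_x\cap\fq)\le c(x)+\dim\fq-N,
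\end{equation}
with equality if and only if $\fq$ is full. If $\fq$ is $P$-stable, then Lemma~\ref{lem: loci}(3) gives
\begin{equation}\label{eqn: semicontinuity}
d(y,\fq)\le d(x,\fq)\quad\text{for $y\in Y_P$ near $x$.}
\end{equation}

\begin{lem}\label{lem: Borel step}
Let $x\in Y$ be good, and let $B$ be non-critical. Arbitrarily close to $x$ there are dominant points $y\in Y_B$, of any prescribed tame type $\xi$, with $c(y)\le c(x)$. The inequality can be made strict unless $\fb$ is full at~$x$.
\end{lem}
\begin{proof}
Good points are Zariski dense in $Z_B$ near~$x$, so $Y_B^\red=Z_B^\red$ there. On this space $\kappa$ is finite and generically \'etale. Choose a dominant point $y$ at which it is \'etale. Then $d\kappa$ is surjective on $T_yY_B$, so $\fb$ is full at $y$ by Lemma~\ref{lem: leaves}(2). By \eqref{eqn: count} and \eqref{eqn: semicontinuity},
\[c(y)+\ell=d(y,\fb)\le d(x,\fb)\le c(x)+\ell,\]
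and the last inequality is strict unless $\fb$ is full at~$x$.
\end{proof}

\begin{lem}\label{lem: parabolic step}
Let $x$ be minimal, let $B$ be non-critical, and let $P\supset B$ have semisimple rank one. Arbitrarily close to $x$ there are doubly non-critical minimal points $y\in Y_P$ at which $\fp$ is full.
\end{lem}
\begin{proof}
Let $U$ be a small neighbourhood of $x$ in~$Y_P$. Good points of $Z$ near $x$ lie in~$Y$, so $U$ contains doubly non-critical points by Proposition~\ref{prop: rank one}. Among these, choose $y$ with $c(y)$ least. Let $B_1,B_2$ be its two Borel subgroups.

Near $y$ we have $Y_{B_i}\subset U$. The dominant points of $Y_{B_i}$ near $y$ are doubly non-critical, because $e_\alpha\ne0$ is an open condition. By Lemma~\ref{lem: Borel step} and the choice of~$y$, both $\fb_1$ and $\fb_2$ are full at~$y$. The spaces $\fb_i\cap\ff_\tau$ are different hyperplanes of $\fp\cap\ff_\tau$, so $\fp$ is full at~$y$. Finally
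\[c(y)+\ell+1=d(y,\fp)\le d(x,\fp)\le c+\ell+1,\]
so $y$ is minimal.
\end{proof}

Write $\mathrm{ht}_B$ for the height function on roots defined by~$B$. For $m\ge0$ put
\[\fq_m(B)=\ft\oplus\bigoplus_{\mathrm{ht}_B(\beta)\ge-m}\fg_\beta.\]

\begin{prop}\label{prop: height}
For every minimal point $x$, every non-critical $B$ and every $m\ge0$, the subspace $\fq_m(B)$ is full at~$x$.
\end{prop}
\begin{proof}
We argue by induction on~$m$, for all $x$ and $B$ simultaneously. The case $m=0$ follows from Lemma~\ref{lem: Borel step}. Let $m\ge1$. By \eqref{eqn: sum}, it suffices to show that $\fb\oplus\fg_{-\gamma}$ is full at $x$ for each root $\gamma$ of height~$m$.

Choose a simple root $\alpha$ with $\langle\gamma,\alpha^\vee\rangle>0$, and let $s$ and $P$ be attached to~$\alpha$. Put
\[\mathrm{ht}_P(\beta)=\tfrac12\bigl(\mathrm{ht}_B(\beta)+\mathrm{ht}_B(s\beta)\bigr)=\mathrm{ht}_B(\beta)-\tfrac12\langle\beta,\alpha^\vee\rangle,\qquad\fq=\ft\oplus\bigoplus_{\mathrm{ht}_P(\beta)>-m}\fg_\beta.\]
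The function $\mathrm{ht}_P$ is linear, and non-negative on the roots of~$P$. So $\fq$ is $P$-stable and contains~$\fp$. It contains $\fg_{-\gamma}$, because $\mathrm{ht}_P(\gamma)<m$.

Take $y$ close to $x$ as in Lemma~\ref{lem: parabolic step}, with Borel subgroups $B_1,B_2\subset P$. Since $\mathrm{ht}_P$ is the average of $\mathrm{ht}_{B_1}$ and $\mathrm{ht}_{B_2}$, each root occurring in $\fq$ has height greater than $-m$ for at least one~$B_i$. Therefore
\[\fq=\fq^{(1)}+\fq^{(2)},\qquad\text{where }\fq^{(i)}=\fp+\bigl(\fq\cap\fq_{m-1}(B_i)\bigr).\]
As $y$ is minimal, $\fq_{m-1}(B_i)$ is full at $y$ by induction, and so is~$\fp$ by the choice of~$y$. By \eqref{eqn: sum} for~$B_i$, each $\fq^{(i)}$ is full at~$y$. Both contain~$\fp$, so \eqref{eqn: sum} shows that $\fq$ is full at~$y$. Hence
\[d(x,\fq)\ge d(y,\fq)=c+\dim\fq-N.\]
By \eqref{eqn: count}, $\fq$ is full at~$x$, and so is its subspace $\fb\oplus\fg_{-\gamma}$.
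\end{proof}

Taking $m$ large, we see that $J_x=\ff_\tau$ for every minimal $x$ and every~$\tau$. Now $T_xY_\tau$ is the common kernel of the $d\nu_\sigma$ with $\sigma\ne\tau$. So $d\nu$ is surjective on $T_xY$ at every minimal point. Applying Lemma~\ref{lem: Borel step} with $\xi=1$, once for each~$v$, we find a minimal point which is crystalline. This proves Theorem~\ref{thm: fern}.\qed

\section{Local deformation rings}\label{sec: local}

\subsection{Types all of whose lifts are good}
Let $K/\Qp$ have degree $d$ and residue field of order~$q$. Take $H$ to be defined over~$\cO$. Fix $\rhobar:\Gal_K\to H(\F)$ and a crystalline lift $\psi$ of $\rhobar\bmod H'$. Let $R^\square$ be the ring of lifts inducing~$\psi$. Its irreducible components have dimension at least $1+(1+d)\dim\fg$. If $H^2(\Gal_K,\fg_\F)=0$, then it is a power series ring over $\cO$ of this dimension.

For an inertial type $\xi$ and a regular Hodge type~$\bv$, let $R^{\xi,\bv}$ be the $\cO$-flat potentially crystalline quotient of~$R^\square$. If it is non-zero, then $R^{\xi,\bv}[1/p]$ is regular of pure dimension $\dim\fg+dN$ \cite[Thm.~3.3.8]{BG}. Let $h$ be the largest Coxeter number of a simple factor of~$H'$.

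\begin{lem}\label{lem: good type}
Suppose that $p>2h+1$, and that $\rhobar$ has a crystalline lift of regular Hodge type. Then there are $\xi$ and a regular $\bv$ such that $R^{\xi,\bv}$ is non-zero and all of its $\Qpbar$-points are good.
\end{lem}
\begin{proof}
The morphism from the generic fibre of a semistable deformation ring to the stack of Weil--Deligne representations is flat (\cite[Prop.~3.3.2]{BG}, in its fixed determinant form). Restrict it to the locus where the monodromy operator vanishes. There the conditions of Definition~\ref{defn: good} hold on a dense open subset. So $\rhobar$ has a good crystalline lift~$x$.

The de Rham locus at $x$ in the generic fibre of $\Spf R^\square$ has dimension $\dim\fg+dN$. Cutting by that many functions, we obtain a subspace $Z$ which is quasi-transverse at~$x$. By Lemmas~\ref{lem: leaves}(3) and~\ref{lem: accumulation}, $Z$ has a good point of inertial type $\xi=\mu\circ\omega$. Here $\mu$ is the sum of the positive coroots, and $\omega$ is a tame character of order $q-1$. Let $\bv$ be the Hodge type of this point.

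For a root $\beta$ we have $\beta\circ\xi=\omega^{2\,\mathrm{ht}(\beta)}$. Also $|\mathrm{ht}(\beta)|\le h-1$ and $(q-1)/2>h$. So $\beta\circ\xi\ne1$. An element of the Weyl group fixing $\xi$ sends simple roots to roots of height congruent to $1$ modulo $(q-1)/2$. These roots are simple, so the element is trivial. Thus the centraliser of $\xi$ in $H$ is~$T$. As $\xi$ is invariant under Frobenius, any extension of $\xi$ to $W_K$ takes values in~$T$. Its composite with each root is ramified, so every point of $R^{\xi,\bv}$ is good.
\end{proof}

\subsection{Special fibres of potentially crystalline deformation rings}
In this subsection the group is $\GL_n$, with $p>n\ge2$. For a finite extension $K'/\Qp$, let $R_n(K')$ be the crystalline lifting ring of the trivial representation of $\Gal_{K'}$, with weights $0,-1,\dots,1-n$ at every embedding. Its generic fibre is regular. Its irreducible components are stable under conjugation by matrices congruent to~$1$ \cite[Lem.~1.2.2]{BLGGT}. If one $\Qpbar$-point of a geometrically irreducible component is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}, then all are. We then call the component potentially diagonalizable.

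We use the stack $\cX_n$ of \'etale $(\varphi,\Gamma)$-modules~\cite{EG}, whose diagonal is affine and of finite type. By \cite[Prop.~4.8.10, Thm.~4.8.12]{EG}, the potentially crystalline representations of a given type define a closed substack, which is a $p$-adic formal algebraic stack, flat and of finite type over~$\cO$. Its pullback to a lifting ring is the potentially crystalline quotient, which is therefore a versal ring for it. Recall also that formal objects of an algebraic stack over a complete Noetherian local ring are uniquely effective \cite[Tag~07X8]{Sta}.

\begin{prop}\label{prop: special fibre}
Let $\varrho:\Gal_K\to\GL_n(\F[[z]])$ be a point of a potentially crystalline lifting ring, of arbitrary Hodge type. Then there is a finite extension $K'/K$ such that, after enlarging~$\cO$, the restriction $\varrho|_{\Gal_{K'}}$ is a point of a potentially diagonalizable component of $R_n(K')$.
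\end{prop}
\begin{proof}
We will put $\varrho$ in an irreducible family which is generically triangular, and whose triangular locus contains symmetric powers of two-dimensional objects.

Enlarge $K$ so that $\varrho\bmod z$ is trivial, $\mu_p\subset K$, and $K(\mu_{p^\infty})/K$ is totally ramified. Let $k_K((u))$ be the field of norms of this extension. Put $f=[k_K:\F_p]$, and assume that $k_K$ embeds in~$\F$. For an $\F$-algebra $A$ put $\bE_A^+=(k_K\otimes_{\F_p}A)[[u]]$ and $\bE_A=\bE_A^+[1/u]$, so that $\varphi(u)=u^p$.

\emph{Step 1: canonical actions.} Suppose that $X,X'\in\GL_n(\bE_A)$, that $X^{\pm1}$ have poles of order at most~$e$, and that $X'X^{-1}\equiv1\bmod u^j$, where $(p-1)j>2e$. Then $g\mapsto X\varphi(g)X'^{-1}$ is a contraction of $1+u^jM_n(\bE_A^+)$. So there is a unique $g\equiv1\bmod u^j$ with $gX'=X\varphi(g)$.

We may take $X'=\gamma(X)$, for $\gamma$ in an open subgroup $\Gamma'\subset\Gamma$ depending only on $e$ and~$j$. So the $\varphi$-module with matrix $X$ has a unique commuting semilinear action of $\Gamma'$ by matrices congruent to $1$ modulo~$u^j$, and this action is continuous. (This is the idea behind the canonical actions of Caruso and Liu~\cite{CL}.) We obtain a $(\varphi,\Gamma)$-module for the fixed field $K'$ of~$\Gamma'$.

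\emph{Step 2: an irreducible family.} By effectivity, $\varrho$ comes from an \'etale $(\varphi,\Gamma)$-module over $\bE_{\F[[z]]}$. This module is free, since $\F[[z,u]][1/u]$ is a principal ideal domain. Choose a basis lifting the trivial basis modulo~$z$, and let $X\equiv1\bmod z$ be the matrix of~$\varphi$. The big cell of the affine Grassmannian is open. Hence $X=X^-X^+$, where $X^+\in\GL_n(\bE^+_{\F[[z]]})$, and $X^-$ is a polynomial in $u^{-1}$ with constant term~$1$ and determinant~$1$. By Step~1, after a change of basis congruent to $1$ modulo~$z$, we may assume that $X^+$ is a polynomial in~$u$, of degree less than some~$j'$.

Let $a$ be a large multiple of $p-1$, and put $\mu=a\cdot(1-n,3-n,\dots,n-1)$. Let $V_n$ be the variety over $\F$ of products $X^-X^+$ of the above shape, in which each of the $f$ components of $X^-$ lies in the Schubert variety of~$u^\mu$. Schubert varieties for $\SL_n$ are normal~\cite{Fal}. So $V_n$ is a normal, geometrically irreducible affine variety, and its completed local ring $S_n$ at the identity is a domain. Our matrix $X$ defines a homomorphism $S_n\to\F[[z]]$.

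Define $V$ in the same way in rank two, with the same $a$ and with $j'=1$. Let $S$ be its completed local ring at the identity. Then $\Sym^{n-1}$ maps $V$ to~$V_n$. As $p>n$, this map is injective on tangent spaces, so $S_n\to S$ is surjective.

For small enough $\Gamma'$, Step~1 gives $(\varphi,\Gamma)$-modules for $K'$ over $V_n$ and~$V$. By uniqueness they are compatible with $\Sym^{n-1}$, and the first pulls back to the module of $\varrho|_{\Gal_{K'}}$. From now on we work over~$K'$. We obtain lifts of the trivial representation over $S_n$ and~$S$. Since $S_n\to S$ is surjective, we can choose their bases compatibly with $\Sym^{n-1}$. It suffices to show that the lift over $S_n$ lies on a potentially diagonalizable component of $R_n=R_n(K')$.

\emph{Step 3: the triangular locus.} Let $\fM$ be the standard lattice, and put $m_i=\mu_1+\dots+\mu_i$. The operator $\varphi_i=u^{-m_i}\wedge^i\varphi$ preserves $\wedge^i\fM$. Consider the open subset of $V_n$ on which locally $X=gu^\mu g'$ with $g,g'\in\GL_n(\bE^+)$. There $\varphi_i\bmod u$ has rank one, and its image is spanned by the wedge product of the first $i$ columns of~$g$. Let $b_i$ be the trace of $\varphi_i^f\bmod u$ on one of the $f$ components, with $b_0=1$. Let $V_n^\circ$ be the open subset where moreover the $b_i$ are non-zero and the $a_i=b_i/b_{i-1}$ are pairwise distinct.

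Over $V_n^\circ$, the module $\wedge^i\fM/u$ is the direct sum of a line on which $\varphi_i$ is bijective and a summand on which it is nilpotent. For $v$ in the line, take the limit as $m\to\infty$ of $\varphi_i^m$ applied to lifts of $\varphi_i^{-m}v$. This lifts the line equivariantly, and the lift spans the unique rank one summand $L_i\subset\wedge^i\fM$ which is stable and \'etale for~$\varphi_i$.

The $L_i$ are the Pl\"ucker lines of a flag $\fM_\bullet$. Indeed, suppose that $L_{i-1}=\wedge^{i-1}\fM_{i-1}$. Then $L_{i-1}\wedge\fM$ is a $\varphi_i$-stable summand whose reduction contains the image of~$\varphi_i$. So it contains~$L_i$, which defines~$\fM_i$. By uniqueness the flag is $\Gamma'$-stable.

Since $p-1$ divides~$m_i$, multiplying by $u^{-m_i/(p-1)}$ gives local bases of $L_i[1/u]$ in which $\varphi$ has constant matrix. The group $\Gamma'$ acts on these by $\varphi$-invariant scalars congruent to $1$ modulo~$u$, hence trivially. So the graded pieces of $\fM_\bullet[1/u]$ are locally the unramified modules $\mathrm{ur}(a_i)$ on which $\varphi^f$ acts by~$a_i$.

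Let $V^\circ\subset V$ be the analogous open subset, with the further conditions $(a_1/a_2)^i\ne1$ for $0<i<n$. It is non-empty. Indeed, $b_1$ is non-zero and linear in each component of $X^+\in\GL_2^f$, and $b_2$ is the product of their determinants, so $a_1/a_2=b_1^2/b_2$ is non-constant. Over $V^\circ$, in a basis adapted to the flag, the matrix of $\varphi$ is $u^{(-a,a)}$ times an upper triangular element of $\GL_2(\bE^+)$. So $\Sym^{n-1}$ maps $V^\circ$ to $V_n^\circ$, compatibly with flags. In particular $V_n^\circ$ is dense in~$V_n$.

\emph{Step 4: lifting the triangular locus.} Let $\cY_n$ classify \'etale $(\varphi,\Gamma)$-modules over $\cO$-algebras in which $p$ is nilpotent, with a full flag and isomorphisms $\mathrm{gr}_i\cong\mathrm{ur}(a_i)\otimes\varepsilon^{1-i}$. Here the $a_i$ and their differences are required to be units. Extensions are classified by $H^1$ of the Herr complex, which is perfect and commutes with base change \cite[Lem.~5.1.2, Thm.~5.1.22]{EG}. Since $\varepsilon\equiv1\bmod\varpi$, the relevant groups $H^0$ and $H^2$ vanish. So $\cY_n$ is an iterated vector bundle over the space of the~$a_i$. It is thus a smooth affine $p$-adic formal scheme.

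The points of $\cY_n$ over rings of integers are ordinary of weights $0,\dots,1-n$, hence semistable. They are crystalline, because $a_i\ne a_{i+1}$. These points are Zariski dense, so $\cY_n$ maps to the crystalline substack $\cX_n^\crys$ for these weights. The torus torsor over $V_n^\circ$ of trivialisations of the graded pieces maps to~$\cY_n$. As $V_n$ is reduced and $V_n^\circ$ is dense, $V_n$ also maps to $\cX_n^\crys$. So our lift over $S_n$ is given by a homomorphism $R_n\to S_n$.

Give $R_n$ its $\varpi$-adic topology. By effectivity there is a morphism $\Spf R_n\to\cX_n^\crys$. Modulo each power of $\varpi$ it is flat with geometrically regular fibres, because a versal ring is a completed local ring of a smooth chart \cite[Tag~0DQT]{Sta}, and the chart is excellent. Write
\[\Spf B_n=\cY_n\times_{\cX_n^\crys}\Spf R_n.\]
Then $B_n$ is topologically of finite type over $R_n$, hence Noetherian. It is $\cO$-flat, and $B_n/\varpi$ is regular. So $B_n$ is a finite product of regular domains, indexed by the connected components of $\Spec B_n/\varpi$.

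The pullback of the torus torsor to $\Spec S_n$ is irreducible and dominates $\Spec S_n$. It maps to $\Spec B_n/\varpi$, and so singles out one factor $B_n'$ of~$B_n$. Let $\fc$ be a minimal prime of $R_n$ contained in the kernel of $R_n\to B_n'$. Then $R_n\to S_n$ kills~$\fc$.

\emph{Step 5: conclusion.} Repeat Step~4 for~$V$, using the open part of $\cY_2$ on which the $a_1^i-a_2^i$, $0<i<n$, are units. We get an $\cO$-flat domain $B'$ over $R_2(K')$. All the constructions are compatible with $\Sym^{n-1}$. So there is a homomorphism $B_n'\to B'$ lying over $\Sym^{n-1}:R_n\to R_2(K')$.

The kernel of $R_2(K')\to B'$ is therefore a point of $\Spec R_2(K')[1/p]$ which maps to $\Spec R_n/\fc$. So does any closed point of $\Spec R_2(K')[1/p]$ in its closure. Hence $\Spec R_n/\fc$ contains the $(n-1)$st symmetric power of a two-dimensional crystalline representation of weights $0,-1$. That representation is potentially diagonalizable by \cite[Lem.~4.4.1]{GK}, and so is its symmetric power.
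\end{proof}

\section{Global deformation rings}\label{sec: global}

\subsection{Finiteness}
Let $G$ be a smooth affine group over~$\cO$, with $H=G^\circ$ split reductive and $G/G^\circ$ finite and constant. Assume that $G'=H'$ is non-trivial. Let $F$, $S$, $\rhobar$ and $\psi$ be as in the introduction. We assume that for each $v|p$ the group $\rhobar(\Gal_{F_v})$ lies in $G^\circ(\F)$, and that $\psi|_{\Gal_{F_v}}$ is crystalline. Let $\cG_n$ be the group of~\cite{CHT}, with identity component $\GL_n\times\GL_1$.

\begin{defn}\label{defn: large}
We say that $\rhobar$ is \emph{large} if there is a homomorphism $r$ over $\cO$ from $G$ to one of $\GO_n$, $\GSp_n$, $\cG_n$ with the following properties.
\begin{enumerate}
\item $p\ge2(n+1)$, and the derivative of $r$ is injective on~$\fg_\F$.
\item For each complex conjugation~$c$, the multiplier of $r(\rhobar(c))$ is $1$ in the case of $\GO_n$, and $-1$ in the other cases.
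\item In the case of $\cG_n$, the preimage of $\cG_n^\circ$ under $r\circ\rhobar$ is $\Gal_{F_1}$ for an imaginary CM field $F_1$ not containing~$\zeta_p$. In the other cases put $F_1=F$.
\item The $n$-dimensional representation of $\Gal_{F_1(\zeta_p)}$ given by $r\circ\rhobar$ is absolutely irreducible.
\end{enumerate}
\end{defn}

\begin{rem}\label{rem: large}
If $p\ge2(\dim\fg+1)$, then the Killing form of $\fg$ is perfect. So under the hypotheses of Theorem~\ref{ithm: main} we can take $r$ to be the adjoint representation $G\to\GO(\fg)$.
\end{rem}

Assume that $\rhobar$ is large. In the orthogonal and symplectic cases, replace $F_1$ by an imaginary quadratic extension of $F$ which is split above~$p$ and linearly disjoint from the field cut out by $\rhobar$ and~$\zeta_p$. In all cases a lift $\rho$ of $\rhobar$ then gives a totally odd polarized representation $r_\rho$ of $\Gal_{F_1}$ \cite[\S\S1.1, 2.1]{BLGGT}. Its multiplier is determined by~$\psi$.

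The $\Gal_{F_1}$-module $\mathfrak{gl}_n(\F)$ is semisimple, because $p>2n-2$ \cite{Ser94}. So $\fg_\F$ is a direct summand of $\mathfrak{sl}_n(\F)$, and
\[H^0(\Gal_{F},\fg_\F)=H^0(\Gal_{F},\fg_\F^*(1))=0.\]
In particular the lifts inducing~$\psi$, taken up to conjugation by elements of $G'$ congruent to~$1$, are classified by a ring~$R$. The map $H^1(\Gal_{F,S},\fg_\F)\to H^1(\Gal_{F_1},\mathfrak{gl}_n(\F))$ is injective. So $R$ is a quotient of a universal deformation ring of~$r_{\rhobar}$, and it is topologically generated by the traces of~$r_\rho$.

Choose a representative of the universal deformation. This makes $R$ an algebra over $R_p=\widehat\bigotimes_{v|p}R_v^\square$. Given types $\xi=(\xi_v)$ and $\bv=(\bv_v)$, put
\[R_p^{\xi,\bv}=\widehat\bigotimes_{v|p}R_v^{\xi_v,\bv_v},\qquad R^{\xi,\bv}=R\otimes_{R_p}R_p^{\xi,\bv}.\]
Our only automorphic input is the following.

\begin{thm}[Barnet-Lamb, Gee, Geraghty, Taylor]\label{thm: BLGGT}
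Let $L$ be an imaginary CM field not containing $\zeta_p$, such that $L/L^+$ is unramified at finite places and split above~$p$. Let $\overline r$ be a totally odd polarized $n$-dimensional mod $p$ representation of $\Gal_L$. Assume that it is unramified outside $p$ and absolutely irreducible on $\Gal_{L(\zeta_p)}$, and that $p\ge2(n+1)$. For one place of $L$ above each $p$-adic place of $L^+$, choose a potentially diagonalizable component of a crystalline lifting ring of regular weight.

Then there is a finite CM extension $L'/L$, with $\overline r|_{\Gal_{L'(\zeta_p)}}$ absolutely irreducible, for which the following ring is finite over~$\cO$: the ring of polarized deformations of $\overline r|_{\Gal_{L'}}$ which have Teichm\"uller multiplier, are unramified outside~$p$, and lie on the base changes of the chosen components.
\end{thm}
\begin{proof}
By \cite[Thm.~4.3.1]{BLGGT} there is a lift of this kind over~$L$. By \cite[Thm.~4.5.1]{BLGGT} it becomes automorphic over a suitable~$L'$. The residual image is adequate by \cite[Prop.~2.1.2]{BLGGT}, so \cite[Thm.~2.3.2]{BLGGT} gives the finiteness.
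\end{proof}

\begin{prop}\label{prop: finite}
If $\rhobar$ is large, then every $R^{\xi,\bv}$ is a finite $\cO$-algebra.
\end{prop}
\begin{proof}
Suppose not. After enlarging $\cO$, there is then a local homomorphism $R^{\xi,\bv}\to\F[[z]]$ whose image is not contained in~$\F$. Let $\rho$ be the corresponding lift.

At each place not dividing~$p$, inertia acts quasi-unipotently on $r_\rho$. As we are in characteristic~$p$, it acts through a finite group. For $v|p$, the ring $R_v^{\xi_v,\bv_v}$ is reduced and $\cO$-flat. So the restriction of $r_\rho$ to $\Gal_{F_v}$ is a point of a potentially crystalline lifting ring for $\GL_n$, and Proposition~\ref{prop: special fibre} applies to it.

By \cite[Lem.~4.1.2]{CHT}, there is a totally real extension $L^+/F$ whose completions at any given finite set of finite places are as large as we wish, and which is linearly disjoint from the field cut out by $\rhobar$, $\zeta_p$ and~$F_1$. We choose it so that the hypotheses of Theorem~\ref{thm: BLGGT} hold for $L=L^+F_1$, and so that $r_\rho|_{\Gal_L}$ is unramified outside $p$ and lies on potentially diagonalizable components above~$p$.

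That theorem shows that $r_\rho|_{\Gal_{L'}}$ is conjugate to a representation over~$\F$. So $r_\rho$ has finite image, and its traces lie in~$\F$. Since these traces generate~$R$, this is a contradiction.
\end{proof}

\subsection{Density of crystalline points}
Let $X$ be the rigid generic fibre of $\Spf R$, and let $D=[F:\Q](\ell+N)$. We apply Section~\ref{sec: fern} to the fields $F_v$, $v|p$.

\begin{thm}\label{thm: main}
Suppose that $\rhobar$ is odd and large.
\begin{enumerate}
\item Every irreducible component of $X$ which contains a good point has dimension~$D$, and the crystalline good points are Zariski dense in it.
\item If each $\rhobar|_{\Gal_{F_v}}$, $v|p$, has a crystalline lift of regular Hodge type, then $X$ has a good point.
\item If in addition $H^2(\Gal_{F_v},\fg_\F)=0$ for all $v|p$, then $R$ is an $\cO$-flat complete intersection of dimension $1+D$, and the crystalline good points are Zariski dense in $X$ and in $\Spec R$.
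\end{enumerate}
\end{thm}
\begin{proof}
Write $h^i=\dim H^i(\Gal_{F,S},\fg_\F)$. The ring $R$ is a quotient of a power series ring over $\cO$ in $h^1$ variables by $h^2$ relations. By the Euler characteristic formula and oddness, $h^1-h^2=D$. So the irreducible components of $\Spec R$ have dimension at least $1+D$, and those of $X$ have dimension at least~$D$.

(1) Let $x$ be a good point, of types $\xi$ and~$\bv$. Its de Rham deformations over Artinian rings factor through $R^{\xi,\bv}$, which is finite over $\cO$ by Proposition~\ref{prop: finite}. So $X^\red$ is quasi-transverse at~$x$, and Theorem~\ref{thm: fern} applies.

(2) A principal nilpotent element $e\in\fg_E$ has nilpotent image in $\mathfrak{gl}_n$, so $(\operatorname{ad}e)^{2n-1}=0$. Hence $h\le n$, and $p>2h+1$. Choose $\xi$ and $\bv$ as in Lemma~\ref{lem: good type}, so that all $\Qpbar$-points of $R^{\xi,\bv}$ are good. If there are $m$ places above~$p$, then
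\[\dim R_p^{\xi,\bv}=1+m\dim\fg+[F:\Q]N.\]
We use the presentation of the global ring over the local ones, due to Kisin and Balaji and recalled in \cite[Prop.~4.1.1]{BG}. (There the determinant is fixed modulo the derived group of~$G$. The proof is a computation in the cohomology of the adjoint module, and is the same for~$G'$.) Since $H^0(\Gal_F,\fg_\F^*(1))=0$, it shows that a power series ring over $R$ in $\dim\fg$ variables has a presentation over $R_p$ in which the relations outnumber the variables by $(m-1)\dim\fg+[F:\Q]N$. Hence $\dim R^{\xi,\bv}\ge1$. As this ring is finite over~$\cO$, it has a $\Qpbar$-point.

(3) Now $R_p$ is regular, and $R_p^{\xi,\bv}$ has codimension $D$ in it. Let $\fc$ be a minimal prime of~$R$, and write $R/\fc$ as a quotient of a power series ring over~$R_p$. Serre's inequality for intersections in a regular local ring \cite[Ch.~V]{Ser00} gives
\[\dim R^{\xi,\bv}/\fc\ge\dim R/\fc-D\ge1.\]
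The ring on the left is finite over~$\cO$. So it has dimension one and has a $\Qpbar$-point, and $\dim R/\fc=1+D$.

It follows that $R$ is a complete intersection in which $p$ lies in no minimal prime, and hence that $R$ is $\cO$-flat. The irreducible components of $X$ are the generic fibres of the $\Spf R/\fc$ \cite[Thm.~2.3.1]{Con}. Each contains a good point, so density in $X$ follows from~(1). Density in $\Spec R$ follows because $R$ is $\cO$-flat.
\end{proof}

The Selmer groups, whose vanishing is an input to earlier forms of the infinite fern, now appear in the conclusion.

\begin{cor}
Let $\rhobar$ be odd and large, and let $Z$ be an irreducible component of $X$ containing a good point. Then $X$ is generically reduced along $Z$ if and only if the group
\[\ker\Bigl(H^1(\Gal_{F,S},\fg)\to\bigoplus_{v|p}H^1(\Gal_{F_v},\fg)/H^1_f(\Gal_{F_v},\fg)\Bigr)\]
vanishes at a Zariski dense set of crystalline good points of~$Z$.
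\end{cor}
\begin{proof}
At such a point $x$, this group is the kernel of $d\nu$ on $T_xX$. If it vanishes, then $\dim T_xX\le D$, so $X$ is smooth at~$x$. The converse follows from the last assertion of Theorem~\ref{thm: fern}.
\end{proof}

\begin{rem}
Suppose that $G^\circ$ is semisimple and $\zeta_p\notin F_v$. Both local hypotheses hold at $v$ if $\rhobar|_{\Gal_{F_v}}$ takes values in a Borel subgroup, and no root composed with its torus part is the cyclotomic character. Indeed, $H^2$ then vanishes on $\ft_\F$ and on every root space. So a crystalline lift of the torus part with very dominant weights extends to a lift in the Borel subgroup, and this lift is crystalline. In particular both hypotheses hold if $F_v=\Qp$ and $\rhobar|_{\Gal_{F_v}}$ is trivial. By \cite[Prop.~3.2]{Cal}, there are totally real fields $F$, split at~$p$, with odd surjections $\Gal_F\to E_8(\F_p)$ which are trivial above~$p$. Theorem~\ref{ithm: main} applies to these for every $p\ge499$.
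\end{rem}

\end{document}
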